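\documentclass[12pt]{amsart}

\usepackage{amssymb, enumerate, hyperref}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{rems}[theorem]{Remarks}

\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\N{\mathbb{N}}
\def\D{\mathbb{D}}
\def\B{\mathcal{B}}
\def\a{\alpha}
\def\b{\beta}
\def\l{\lambda}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[A sharp quantified Katznelson--Tzafriri theorem]{A sharp quantified Katznelson--Tzafriri theorem for semigroups on Hilbert spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that a bounded $C_0$-semigroup on a Hilbert space decays on the domain of its generator at least as fast, up to a constant factor, as a normal semigroup with the same resolvent norms on the imaginary axis. This gives the optimal rate of decay for every resolvent bound. We also prove a quantified Katznelson--Tzafriri theorem for analytic Besov functions and arbitrary boundary spectrum. There the normal rate holds up to a smoothness term and a factor $\log^*t$, and no smaller power of $\log^*t$ suffices.
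\end{abstract}

\maketitle

\section{Introduction}

The theorem of Katznelson and Tzafriri \cite{KT86}, published in 1986, says that $\|S^n(I-S)\|\to0$ whenever $S$ is a power-bounded operator whose spectrum meets the unit circle at most at $1$. In its general form $I-S$ is replaced by $f(S)$, where $f$ has summable Taylor coefficients and is of spectral synthesis for the unimodular part of the spectrum. Versions for $C_0$-semigroups were given in \cite{ESZ92} and \cite{Vu92}. On Hilbert spaces it is enough for $f$ to vanish on the boundary spectrum \cite{Lek09,Sei15}. Batty and Seifert extended this to the algebra $\B$ of analytic Besov functions on the right half-plane $\C_+$, as follows \cite[Corollary~1.3]{BS}.

\begin{theorem}\label{BSthm}
Let $(T(t))_{t\ge0}$ be a bounded $C_0$-semigroup on a Hilbert space, with generator $-A$. If $f\in\B$ vanishes on $\sigma(A)\cap i\R$ and at infinity, then $\|T(t)f(A)\|\to0$ as $t\to\infty$.
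\end{theorem}

This statement gives no rate. In applications, such as energy decay for damped waves, one has a lower bound for the function
\[
\delta(s):=\|(A-is)^{-1}\|^{-1},\qquad s\in\R,
\]
(taken to be $0$ when $is\in\sigma(A)$), and one wants the best rate of decay which it implies. Much of the subject has been organised around this problem; see the survey \cite{BSsurvey}.

The most studied case is that of $\|T(t)A^{-1}\|$ when $\sigma(A)\cap i\R$ is empty and $\|(A-is)^{-1}\|\le M(|s|)$ for a continuous non-decreasing function $M$. Batty and Duyckaerts \cite{BD08} proved an upper bound on Banach spaces which differs from $1/M^{-1}(t)$ by a logarithmic correction. On Hilbert spaces the correction was removed by Borichev and Tomilov \cite{BT10} for polynomial $M$, by Batty, Chill and Tomilov \cite{BCT16} for some regularly varying $M$, and by Rozendaal, Seifert and Stahn \cite{RSS19} for all $M$ of positive increase. Without positive increase the rate $1/M^{-1}(t)$ is false in general. The paper \cite{RSS19} contains a further estimate which often improves on \cite{BD08} in that situation, but it identifies the exact rate only for normal semigroups. For these, with $M$ minimal and unbounded, $\|T(t)A^{-1}\|\sim1/M_{\max}^{-1}(t)$, where
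\[
M_{\max}(r):=\max_{1\le s\le r}M(s)\log(r/s),\qquad r\ge1.
\]

Our first result shows that the normal case is the worst one. Here and below, $C_K$ denotes a constant which depends only on $K$, and which may change from line to line.

\begin{theorem}\label{inf}
Let $(T(t))_{t\ge0}$ be a $C_0$-semigroup on a Hilbert space, with generator $-A$. Assume that $\|T(t)\|\le K$ for all $t\ge0$ and that $A$ is invertible. Then
\begin{equation}\label{infest}
\|T(t)A^{-1}\|\le C_K\sup_{s\in\R}\frac{e^{-t\delta(s)}}{\delta(0)+|s|},\qquad t>0.
\end{equation}
\end{theorem}

No regularity or monotonicity of $\delta$ is assumed, and nothing is lost in the exponent. The estimate is optimal for every function $\delta$ which can occur. Indeed, there is always a normal semigroup with the same $\delta$ for which the reverse inequality holds with constant $1/2$ (Proposition~\ref{normal}).

\begin{corollary}\label{Mmax}
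Let $-A$ generate a bounded $C_0$-semigroup $(T(t))_{t\ge0}$ on a Hilbert space, with $\sigma(A)\cap i\R$ empty. If $\|(A-is)^{-1}\|\le M(|s|)$ for $s\in\R$, where $M$ is any continuous non-decreasing function, then
\[
\|T(t)A^{-1}\|=O\big(1/M_{\max}^{-1}(t)\big),\qquad t\to\infty.
\]
\end{corollary}

For $M$ of positive increase this is the bound $O(1/M^{-1}(t))$ of \cite{BT10,BCT16,RSS19}. If $M(s)=\log s$ for large $s$, it is the bound $O(e^{-2\sqrt t})$, which normal semigroups attain.

We turn to general $f$ and general boundary spectrum. Sharp rates in terms of resolvent norms were known mainly for one finite singularity, possibly together with one at infinity, and again under positive increase or for normal and similar operators \cite{BCT16,RSS19,Sei16,NS20}. There are also criteria in terms of products of the resolvent with a commuting operator; see \cite[Theorem~4.7]{BCT16} and \cite{Wak}. For $f\in\B$, let
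\[
N_f(t):=\sup_{s\in\R}|f(is)|\,e^{-t\delta(s)},\qquad
\omega_f(h):=\int_0^h\sup_{\b\in\R}|f'(\a+i\b)|\,d\a.
\]
The first quantity is essentially the rate of decay for normal semigroups. The second tends to $0$ with $h$, and it is $O(h^\gamma)$ if $f$ is H\"older continuous of order $\gamma\in(0,1]$. Let $\log_k$ be the $k$-fold iterate of $u\mapsto\max\{1,\log u\}$, and let $\log^*u$ be the least $k\ge1$ such that $\log_ku=1$.

\begin{theorem}\label{KTQ}
Let $-A$ generate a bounded $C_0$-semigroup $(T(t))_{t\ge0}$ on a Hilbert space, and let $f\in\B$ be non-constant. As $t\to\infty$,
\begin{enumerate}[\rm(a)]
\item $\|T(t)f(A)\|=O\big(N_f(t)+\omega_f(1/t)\log_kt\big)$ for every $k\in\N$;
\item $\|T(t)f(A)\|=O\big(N_f(ct)+\omega_f(1/t)\big)$ for every $c\in(0,1)$;
\item $\|T(t)f(A)\|=O\big((N_f(t)+\omega_f(1/t))\log^*t\big)$.
\end{enumerate}
\end{theorem}

Under the assumptions of Theorem~\ref{BSthm}, each set $\{s:|f(is)|\ge\varepsilon\}$ is compact and $\delta$ is positive on it, so $N_f(t)\to0$. Thus Theorem~\ref{KTQ} is a quantified form of Theorem~\ref{BSthm}.

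In view of Theorem~\ref{inf} one might expect the factor $\log^*t$ to be removable, but it is not. Theorem~\ref{example} shows that it cannot be replaced by $(\log^*t)^\theta$ for any $\theta<1$, even in the classical case where $\sigma(A)\cap i\R=\{0\}$ and $f(z)=z/(1+z)$. Together with an elementary lower bound, Theorem~\ref{KTQ} also gives a result of Borichev--Tomilov type with no restriction on $\sigma(A)\cap i\R$.

\begin{corollary}\label{holder}
Let $-A$ generate a bounded $C_0$-semigroup $(T(t))_{t\ge0}$ on a Hilbert space, and let $f\in\B$ be H\"older continuous of order $\gamma\in(0,1]$ on $\C_+$. Then $\|T(t)f(A)\|=O(t^{-\gamma})$ as $t\to\infty$ if and only if there is a constant $C$ such that $|f(is)|\le C\delta(s)^\gamma$ for all $s\in\R$.
\end{corollary}

The proofs represent $T(t)f(A)$ by an integral of the squared resolvent, as in \cite{Gom99,SF00,BGT}. We move the contour to within $1/t$ of the edge of the region where the Neumann series controls the resolvent, and the main step is to show that the Plancherel estimate survives there. For a constant resolvent bound, the sharp exponential rate is due to Helffer and Sj\"ostrand \cite{HS10,HS21} and, for contractions, to Wei \cite{Wei21}. Lemma~\ref{local} may be viewed as a version of their weighted estimate which is local in frequency.

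Section~\ref{setting} contains the background, a uniform version of Theorem~\ref{KTQ}, and its discrete counterpart. The proofs are in Section~\ref{proofs}, and the examples showing optimality are in Section~\ref{exs}.

\section{The setting and the main result}\label{setting}

Throughout, $-A$ generates a $C_0$-semigroup $(T(t))_{t\ge0}$ on a non-zero complex Hilbert space $X$, and $\|T(t)\|\le K$ for $t\ge0$. We write $R(\l):=(A-\l)^{-1}$. If $\Re\l<0$, then $R(\l)x=\int_0^\infty e^{\l t}T(t)x\,dt$. Hence $\|R(\l)\|\le K/|\Re\l|$, and Plancherel's theorem gives
\begin{equation}\label{planch}
\int_\R\|R(-r+is)x\|^2\,ds\le\frac{\pi K^2}{r}\|x\|^2,\qquad r>0,\ x\in X.
\end{equation}
The same holds for the adjoints. Points of $\sigma(A)\cap i\R$ lie in the boundary of $\sigma(A)$, so they are approximate eigenvalues. Therefore
\begin{equation}\label{delta}
\delta(s)=\inf\{\|(A-is)x\|:x\in D(A),\ \|x\|=1\},\qquad s\in\R.
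\end{equation}
In particular, $\delta$ is Lipschitz with constant $1$.

The algebra $\B$ consists of the holomorphic functions $f$ on $\C_+$ for which
\[
\varphi_f(\a):=\sup_{\b\in\R}|f'(\a+i\b)|
\]
is integrable over $(0,\infty)$. Such a function is bounded, it extends continuously to $i\R$, and it has a limit $f(\infty)$ as $\Re z\to\infty$. By \cite[Section~4]{BGT}, the formula
\begin{equation}\label{calc}
\begin{split}
\langle f(A)x,y\rangle={}&f(\infty)\langle x,y\rangle\\
&-\frac2\pi\int_0^\infty\a\int_\R\langle R(-\a+i\b)^2x,y\rangle f'(\a+i\b)\,d\b\,d\a
\end{split}
\end{equation}
defines an algebra homomorphism from $\B$ to the bounded operators on $X$. It sends $e^{-tz}$ to $T(t)$, and $(z+\mu)^{-1}$ to $(A+\mu)^{-1}$ for $\mu\in\C_+$. By \eqref{planch},
\begin{equation}\label{calcbound}
\|f(A)\|\le|f(\infty)|+2K^2\int_0^\infty\varphi_f(\a)\,d\a.
\end{equation}
The maximum principle shows that $\varphi_f$ is non-increasing, so
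\begin{equation}\label{omega}
h\varphi_f(h)\le\omega_f(h),\qquad \omega_f(bh)\le b\,\omega_f(h),\qquad h>0,\ b\ge1.
\end{equation}

\begin{theorem}\label{main}
Let $f\in\B$ be non-constant, let $t>0$, and put $Q:=\|f\|_\infty/\omega_f(1/t)$.
\begin{enumerate}[\rm(a)]
\item For every $k\in\N$,
\[
\|T(t)f(A)\|\le C_K\,k\,\big(N_f(t)+\omega_f(1/t)\log_kQ\big).
\]
\item For every $c\in[1/2,1)$,
\[
\|T(t)f(A)\|\le\frac{C_K}{1-c}\big(N_f(ct)+\omega_f(1/t)\big).
\]
\item If $s\in\R$ and $4Kt\delta(s)\le1$, then
\[
|f(is)|\le2\|T(t)f(A)\|+C_K\,\omega_f(1/t).
\]
\end{enumerate}
\end{theorem}

By \eqref{omega}, $Q\le t\|f\|_\infty/\omega_f(1)$ for $t\ge1$. So parts (a) and (b) imply Theorem~\ref{KTQ}, the last assertion of that theorem being the case $k=\log^*Q$.

For the discrete version, let $\B(\D)$ be the algebra of holomorphic functions on the unit disc such that $\int_0^1\max_{|z|=r}|f'(z)|\,dr<\infty$. The polynomials are dense in $\B(\D)$, and the polynomial calculus of a power-bounded operator on a Hilbert space extends continuously to $\B(\D)$; see \cite{Pel82,BSsurvey}.

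\begin{corollary}\label{discrete}
Let $S$ be a power-bounded operator on a Hilbert space, and let $f\in\B(\D)$ be non-constant. For $|z|=1$ let $\eta(z):=\|(z-S)^{-1}\|^{-1}$, with $\eta(z)=0$ if $z\in\sigma(S)$. Let $c\in[1/2,1]$, and put $\ell_n=1$ if $c<1$ and $\ell_n=\log^*n$ if $c=1$. There is a constant $C$ such that, for all $n\ge1$,
\[
\|S^nf(S)\|\le C\ell_n\Big(\max_{|z|=1}|f(z)|e^{-cn\eta(z)}+\int_{1-1/n}^1\max_{|z|=r}|f'(z)|\,dr\Big).
\]
\end{corollary}

\section{The proofs of Theorems \ref{inf} and \ref{main}}\label{proofs}

We begin with a normalisation. Replacing $A$ by $tA$ leaves $K$ unchanged and replaces $\delta(s)$ by $t\delta(s/t)$. If we also replace $f(z)$ by $f(z/t)$, both theorems reduce to the case $t=1$.

Consider the region
\[
\Lambda:=\{a+is:s\in\R,\ a\le\delta(s)-1\}.
\]
It lies in the resolvent set, and $\|R(\l)\|\le3K$ for $\l=a+is\in\Lambda$. This is clear if $a\le-1/3$. Otherwise $\delta(s)-|a|\ge1/3$, and the Neumann series about $is$ gives $\|R(\l)\|\le3$. The identity $R(\l)=R(\mu)+(\l-\mu)R(\l)R(\mu)$ now yields
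\begin{equation}\label{compare}
\|R(\l)x\|\le(1+3K|\l-\mu|)\,\|R(\mu)x\|,\qquad \l,\mu\in\Lambda,\ x\in X.
\end{equation}

The first three lemmas carry \eqref{planch} over to curves in $\Lambda$. In the situation of the first, the pointwise estimate $\|R(d-1+is)\|\le1$ would give only $|J|\,\|x\|^2$ on the right-hand side.

\begin{lemma}\label{local}
Let $d\ge1$, and let $J$ be a compact interval on which $\delta\ge d$. Then
\[
\int_J\|R(d-1+is)x\|^2\,ds\le\Big(\pi+\frac{2|J|}{d}\Big)\|x\|^2,\qquad x\in X.
\]
\end{lemma}

\begin{proof}
Assume that $\|x\|=1$. Let $a=d-1$, $J=[p,q]$ and $m(\l)=\langle R(\l)x,x\rangle$. If $s\in J$ and $y=R(a+is)x$, then $(A-is)y=x+ay$, so $d^2\|y\|^2\le\|x+ay\|^2$. Expanding the square gives
\begin{equation}\label{square}
(2d-1)\|R(a+is)x\|^2\le1+2a\Re m(a+is).
\end{equation}
The function $m$ is holomorphic near the rectangle $[0,a]+iJ$. By Cauchy's theorem,
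\begin{equation}\label{rect}
\int_J\Re m(a+is)\,ds=\int_J\Re m(is)\,ds+\Im h(q)-\Im h(p),
\end{equation}
where $h(s)=\int_0^am(v+is)\,dv$. The integral on the right is at most $|J|/d$.

Fix $s\in J$ and let $V=aR(is)$, so that $\|V\|<1$. Integrating the Neumann series gives $h(s)=\sum_{n\ge1}n^{-1}\langle V^nx,x\rangle$. We use the positivity of the operator Poisson kernel, familiar from proofs of von Neumann's inequality. With $z_\xi=(I-e^{-i\xi}V)^{-1}x$, we have
\[
P(\xi):=1+2\Re\sum_{n\ge1}e^{-in\xi}\langle V^nx,x\rangle=\|z_\xi\|^2-\|Vz_\xi\|^2\ge0.
\]
The function $P$ has mean $1$, and $\sum_{n\ge1}n^{-1}\sin n\xi=(\pi-\xi)/2$ in $L^2(0,2\pi)$. Hence
\[
|\Im h(s)|=\Big|\frac1{2\pi}\int_0^{2\pi}\frac{\pi-\xi}{2}P(\xi)\,d\xi\Big|\le\frac\pi2.
\]
So the left-hand side of \eqref{rect} is at most $|J|/d+\pi$. Now integrate \eqref{square} over $J$, and note that $2d-1\ge d$ and $2d-1\ge2a$.
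\end{proof}

The next lemma shows that local estimates of this kind add up with only a constant loss, provided the intervals are at least as long as the distance from the curve to $i\R$.

\begin{lemma}\label{patch}
Let $r\ge1$ and let $E\subseteq\R$ be a Borel set. Let $\l(s)=a(s)+is$ be a continuous map from $E$ into the resolvent set of $A$, with $-r\le a(s)\le r$. Assume that
\[
\int_{E\cap J}\|R(\l(s))x\|^2\,ds\le L\|x\|^2
\]
for all $x\in X$ and all compact intervals $J$ of length $r$. Then
\[
\int_E\|R(\l(s))x\|^2\,ds\le2\pi K^2(1+5L)\|x\|^2,\qquad x\in X.
\]
\end{lemma}

\begin{proof}
Let $J$ have length $r$, let $\b\in J$, and put $\mu=-r+i\b$. For $s\in E\cap J$ we have $|\l(s)-\mu|^2\le5r^2$, so the resolvent identity gives
\[
\|R(\l(s))x\|^2\le2\|R(\mu)x\|^2+10r^2\|R(\l(s))R(\mu)x\|^2.
\]
Integrate in $s$, apply the assumption to the vector $R(\mu)x$, and then average over $\b\in J$. This gives
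\[
\int_{E\cap J}\|R(\l(s))x\|^2\,ds\le(2+10rL)\int_J\|R(-r+i\b)x\|^2\,d\b.
\]
It remains to sum over the intervals $[nr,(n+1)r]$, $n\in\mathbb Z$, and to use \eqref{planch}.
\end{proof}

Call a function $\rho:\R\to\R$ \emph{admissible} if it is bounded, it is Lipschitz with constant at most $1$, and $0\le\rho\le\delta$. The associated curve
\[
\l_\rho(s):=\rho(s)-1+is,\qquad s\in\R,
\]
lies in $\Lambda$.

\begin{lemma}\label{curve}
Let $\rho$ be admissible and let $r\ge1$. Let $E\subseteq\R$ be a Borel set such that, for every $s\in E$,
\begin{equation}\label{flat}
\rho(s)\le r\qquad\text{and}\qquad\sup_{|s'-s|\le r}|\rho(s')-\rho(s)|\le1.
\end{equation}
Then
\[
\int_E\|R(\l_\rho(s))x\|\,\|R(\l_\rho(s))^*y\|\,ds\le C_K\|x\|\,\|y\|,\qquad x,y\in X.
\]
\end{lemma}

\begin{proof}
First let $d\ge0$, and let $J$ be a compact interval, of any length, on which $\delta\ge d$. Then
\begin{equation}\label{line}
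\int_J\|R(d-1+is)x\|^2\,ds\le C_K\|x\|^2.
\end{equation}
For $d\ge1$ this follows from Lemma~\ref{local} and from Lemma~\ref{patch}, applied with $d$ in place of $r$ and with $L=\pi+2$. For $d<1$ it follows from \eqref{planch} and from \eqref{compare} with $\mu=-1+is$.

Now let $J$ be a compact interval of length $r$ which meets $E$, and let $d=\min_J\rho$. On $J$ we have $\delta\ge d$ and, by \eqref{flat}, $d\le\rho\le d+2$. So \eqref{compare} and \eqref{line} give $\int_J\|R(\l_\rho(s))x\|^2\,ds\le C_K\|x\|^2$. Since $|\rho-1|\le r$ on $E$, a second application of Lemma~\ref{patch} shows that
\[
\int_E\|R(\l_\rho(s))x\|^2\,ds\le C_K\|x\|^2.
\]
The same argument applies to $A^*$, for which $\delta(s)$, $\rho(s)$ and $E$ are replaced by $\delta(-s)$, $\rho(-s)$ and $-E$. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\begin{lemma}\label{contour}
Let $\rho$ be admissible. Let $g$ be bounded and holomorphic on $\{\Re z>-2\}$, let $F(z)=e^{-z}g(z)$, and put
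\[
W(s):=e^{-\rho(s)}\int_0^\infty e^{-v}|g(\l_\rho(s)+v)|\,dv.
\]
Then $F\in\B$, and for all $x,y\in X$,
\[
|\langle F(A)x,y\rangle|\le\int_\R W(s)\,\|R(\l_\rho(s))x\|\,\|R(\l_\rho(s))^*y\|\,ds.
\]
\end{lemma}

\begin{proof}
By Cauchy's estimates, $|F'(z)|\le Ce^{-\Re z}$ for $\Re z\ge-1$. So $F\in\B$, and clearly $F(\infty)=0$.

Let $q(\l)=\langle R(\l)x,R(\l)^*y\rangle$. If $\l=a+is$ ranges over a set on which $a$ and $\|R(\l)\|$ are bounded, then the resolvent identity bounds $|q(\l)|$ by a multiple of $\|R(-1+is)x\|\,\|R(-1+is)^*y\|$. This function of $s$ is integrable by \eqref{planch}, and it vanishes at infinity by the Riemann--Lebesgue lemma. These facts justify the two changes of contour below.

The inner integral in \eqref{calc}, for the function $F$, equals
\[
\frac1i\int_{\Re\l=-\a}q(\l)F'(\l+2\a)\,d\l=\frac1i\int_{\Re\l=-1}q(\l)F'(\l+2\a)\,d\l.
\]
Let $H(\l)=\int_0^\infty F(\l+v)\,dv$, which is bounded and holomorphic for $\Re\l>-2$. Integration by parts gives $\int_0^\infty\a F'(\l+2\a)\,d\a=-H(\l)/4$. By Fubini's theorem, and then Cauchy's theorem in $\Lambda$,
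\[
\langle F(A)x,y\rangle=\frac1{2\pi i}\int_{\Re\l=-1}H(\l)q(\l)\,d\l=\frac1{2\pi i}\int_{\l_\rho}H(\l)q(\l)\,d\l.
\]
Since $|H(\l_\rho(s))|\le eW(s)$, $|\l_\rho'|\le\sqrt2$ and $e\sqrt2<2\pi$, the result follows.
\end{proof}

In both of the following proofs, $\l_\rho$ is essentially a level curve of $|e^{-z}g(z)|$. It therefore inherits its regularity from $g$, which is why no regularity of $\delta$ is needed.

\begin{proof}[Proof of Theorem \ref{inf}]
Take $t=1$. Let $d=\delta(0)$, and let $\nu$ be the supremum in \eqref{infest}, so that $\nu\ge e^{-d}/d$. If $d\le3$, then $\|T(1)A^{-1}\|\le K/d\le e^3K\nu$. So assume that $d>3$, and define
\[
g(z)=\frac1{z+d},\qquad\rho(s)=\log^+\frac1{\nu\,(d+|s|)}.
\]
The definition of $\nu$ implies that $\rho\le\delta$. Moreover $\rho\le\rho(0)\le d$, and $\rho$ is Lipschitz with constant $1/d$. Thus $\rho$ is admissible, and \eqref{flat} holds on $E=\R$ with $r=d$.

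For $v\ge0$ we have $|g(\l_\rho(s)+v)|\le|d-1+is|^{-1}\le3/(d+|s|)$. Hence $W\le3\nu$, and Lemmas \ref{curve} and \ref{contour} give $\|T(1)(A+d)^{-1}\|\le C_K\nu$. Finally, $A^{-1}=(A+d)^{-1}(I+dA^{-1})$ and $\|I+dA^{-1}\|\le2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $t=1$. Let $\omega=\omega_f(1)>0$ and $g(z)=f(z+3)$. By \eqref{omega},
\begin{equation}\label{smooth}
|g'(z)|\le\omega\quad(\Re z>-2),\qquad|f(z)-g(z)|\le3\omega\quad(\Re z\ge0).
\end{equation}
On the line $\Re z=\a$, the derivative of $e^{-z}(f(z)-g(z))$ is bounded by $e^{-\a}(3\omega+2\varphi_f(\a))$. The integral of this over $(0,\infty)$ is at most $7\omega$, so \eqref{calcbound} gives
\begin{equation}\label{error}
\|T(1)f(A)-T(1)g(A)\|\le14K^2\omega.
\end{equation}

We treat (a) and (b) together. Let $c\in[1/2,1]$ and $\kappa\ge1$, and define
\[
\nu=N_f(c)+\kappa\omega,\qquad u(s)=\max\Big\{1,\frac{|g(is)|}{3\nu}\Big\},\qquad\rho(s)=\frac{\log u(s)}c.
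\]
By \eqref{smooth}, $|g(is)|\le|f(is)|+3\omega\le3\nu e^{c\delta(s)}$, so $\rho\le\delta$. Also $u$ is bounded, and it is Lipschitz with constant $1/(3\kappa)$. Hence $\rho$ is admissible. Using \eqref{smooth} again,
\[
|g(\l_\rho(s)+v)|\le3\nu u(s)+\nu(\rho(s)+1+v),\qquad v\ge0.
\]
Since $\rho+2\le2e^{c\rho}=2u$, the weight in Lemma~\ref{contour} satisfies
\[
W(s)\le5\nu e^{-(1-c)\rho(s)}.
\]

Next we divide $\R$ into sets to which Lemma~\ref{curve} applies. Let $r_0=0$ and $r_{j+1}=\kappa e^{cr_j}$ for $j\ge0$. As $e^{r/2}\ge r+1/2$ for all $r$, the sequence is increasing and $r_j\ge j/2$. Let
\[
E_j=\{s\in\R:r_j\le\rho(s)<r_{j+1}\},\qquad j\ge0.
\]
Suppose that $s\in E_j$ and $|s'-s|\le r_{j+1}$. Since $r_{j+1}\le\kappa u(s)$, we have $|u(s')-u(s)|\le u(s)/3$, and therefore $|\rho(s')-\rho(s)|\le2\log(3/2)<1$. Thus \eqref{flat} holds on $E_j$ with $r=r_{j+1}\ge1$. Lemmas \ref{curve} and \ref{contour} now give
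\begin{equation}\label{layers}
\|T(1)g(A)\|\le C_K\,\nu\sum_{j:\,E_j\ne\emptyset}e^{-(1-c)r_j}.
\end{equation}

For (a), take $c=1$ and $\kappa=\log_kQ$. Then $r_1=\log_kQ$ and $r_{j+1}\ge e^{r_j}$, so $r_k\ge\log_1Q\ge\sup\rho$. Hence the sum in \eqref{layers} has at most $k+1$ terms. For (b), take $\kappa=1$. The sum is then at most $\sum_{j\ge0}e^{-(1-c)j/2}\le3/(1-c)$. In each case the assertion follows from \eqref{error} and \eqref{layers}.

For (c), use \eqref{delta} to choose a unit vector $x\in D(A)$ with $\|(A-is)x\|\le1/(2K)$. Then $\|e^{is}T(1)x-x\|\le K\|(A-is)x\|\le1/2$, so $\|T(1)x\|\ge1/2$. Let
\[
G(z)=e^{-z}\,\frac{g(z)-g(is)}{z-is}.
\]
The quotient is holomorphic and bounded by $\omega$ for $\Re z>-2$. By Cauchy's estimates and \eqref{calcbound}, $G\in\B$ and $\|G(A)\|\le3K^2\omega$. Apply the calculus to the identity
\[
e^{-z}\big(g(z)-g(is)\big)(1+z)^{-1}=G(z)\,\frac{z-is}{1+z},
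\]
and evaluate at $(I+A)x$. This gives
\[
T(1)g(A)x-g(is)T(1)x=G(A)(A-is)x.
\]
Hence $|g(is)|\le2\|T(1)g(A)\|+3K\omega$, and (c) follows from \eqref{smooth} and \eqref{error}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Mmax}]
For $r\ge1$, we have $M_{\max}(r)\le t$ if and only if $s^{-1}e^{-t/M(s)}\le1/r$ for all $s\ge1$. Thus
\[
1/M_{\max}^{-1}(t)=\sup_{s\ge1}s^{-1}e^{-t/M(s)}.
\]
Since $\delta(s)\ge1/M(\max\{1,|s|\})$, the supremum in \eqref{infest} is at most $\max\{1,\|A^{-1}\|\}$ times this quantity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{holder}]
Assume first that $f$ is not constant. Cauchy's estimates give $\omega_f(h)\le Ch^\gamma$ for $h>0$. If $|f(is)|\le C\delta(s)^\gamma$, then $N_f(t/2)=O(t^{-\gamma})$, and Theorem~\ref{main}(b) applies. Conversely, suppose that $\|T(t)f(A)\|\le Ct^{-\gamma}$ for large $t$, and hence, with a larger $C$, for all $t>0$. Apply Theorem~\ref{main}(c) with $t=1/(4K\delta(s))$, or let $t\to\infty$ if $\delta(s)=0$. If $f$ is a non-zero constant, the assertion is the Gearhart--Pr\"uss theorem; see Remark~\ref{rems}(a).
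\end{proof}

\begin{proof}[Proof of Corollary \ref{discrete}]
Let $S$ act on $Y$. We use the usual suspension on $X=L^2(0,1;Y)$. Extend $u\in X$ to $(-\infty,1)$ by $u(r-n)=S^nu(r)$, and let $(T(t)u)(r)=u(r-t)$. This is a bounded $C_0$-semigroup, and $Au=u'$ on the space of $H^1$-functions with $u(0)=Su(1)$.

Suppose that $z=e^{-is}\notin\sigma(S)$. The equation $(A-is)u=v$ has the unique solution $u(r)=e^{isr}(u(0)+w(r))$, where
\[
w(r)=\int_0^re^{-is\tau}v(\tau)\,d\tau,\qquad u(0)=\big(z(z-S)^{-1}-I\big)w(1).
\]
So $\|R(is)\|\le\|(z-S)^{-1}\|+2$. Thus $\delta(s)\ge\eta(z)/(1+2\eta(z))$, and this also holds trivially if $z\in\sigma(S)$. Considering separately the cases $\eta(z)\le n^{-1/2}$ and $\eta(z)>n^{-1/2}$, we obtain
\begin{equation}\label{susp}
e^{-cn\delta(s)}\le e^2e^{-cn\eta(z)}+e^{-\sqrt n/6}.
\end{equation}

The function $\tilde f(\l)=f(e^{-\l})$ lies in $\B$, and $T(n)\tilde f(A)$ acts pointwise as $S^nf(S)$. This is clear for polynomials, and it follows in general by density. Moreover
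\[
\frac{\omega_{\tilde f}(1)}{n}\le\omega_{\tilde f}(1/n)\le\int_{1-1/n}^1\max_{|z|=r}|f'(z)|\,dr.
\]
The first inequality allows us to absorb the last term of \eqref{susp}, so the result follows from Theorem~\ref{KTQ}.
\end{proof}

\begin{rems}\label{rems}
(a) Taking $g=1$ and $\rho=\inf\delta$ in Lemmas \ref{curve} and \ref{contour}, and rescaling, gives $\|T(t)\|\le C_Ke^{-t\inf\delta}$. This is the Gearhart--Pr\"uss theorem with the sharp exponent, as in \cite{HS10,HS21,Wei21}. Those papers have explicit constants, whereas we have not tried to optimise $C_K$.

\smallskip
\noindent(b) Theorem~\ref{inf} is false on general Banach spaces, by the example in \cite{BT10}. The qualitative results of \cite{BS} also cover operators on Banach spaces with a bounded $\B$-calculus, and some algebras larger than $\B$. We do not obtain rates in those settings.
\end{rems}

\section{Examples}\label{exs}

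An individual semigroup may decay faster than our upper bounds, as nilpotent semigroups show. The first example shows that no better bound can be deduced from the function $\delta$.

\begin{proposition}\label{normal}
Let $-A$ generate a bounded $C_0$-semigroup on a Hilbert space. There is a normal operator $B$, with $\sigma(B)\subseteq\overline{\C_+}$, which has the same function $\delta$ as $A$. It satisfies
\[
\|e^{-tB}f(B)\|\ge N_f(t)-3\omega_f(1/t),\qquad f\in\B,\ t>0,
\]
and, if $A$ is invertible,
\[
\|e^{-tB}B^{-1}\|\ge\frac12\sup_{s\in\R}\frac{e^{-t\delta(s)}}{\delta(0)+|s|},\qquad t>0.
\]
\end{proposition}

\begin{proof}
For a unit vector $x\in D(A)$, let $b=\Im\langle Ax,x\rangle$ and $z_x=\|(A-ib)x\|+ib$. Since $\langle(A-ib)x,x\rangle$ is real, $\|(A-is)x\|=|z_x-is|$ for all $s\in\R$. Let $\Sigma$ be the closure of the set of these points $z_x$, and let $B$ be a diagonal operator with spectrum $\Sigma$. By \eqref{delta}, $\delta(s)=\operatorname{dist}(is,\Sigma)$, which is the first assertion.

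Given $s$, let $d=\delta(s)$ and choose $z\in\Sigma$ with $|z-is|=d$. Then $\Re z\le d$ and $|z|\le|s|+d\le2|s|+\delta(0)$, which gives the last inequality. Integrating $f'$ along the polygon through $is$, $is+d$, $z+d$ and $z$, and using \eqref{omega}, we find that
\[
|f(z)-f(is)|\le3\omega_f(d)\le3e^{td}\omega_f(1/t).
\]
Hence $|e^{-tz}f(z)|\ge e^{-td}|f(is)|-3\omega_f(1/t)$.
\end{proof}

The second example shows that the successive sets $E_j$ in the proof of Theorem~\ref{main} can really contribute cumulatively.

\begin{theorem}\label{example}
Let $0<\theta<1$ and $f(z)=z/(1+z)$. There exist a bounded $C_0$-semigroup $(T(t))_{t\ge0}$ on a Hilbert space, with bounded generator $-A$ and $\sigma(A)\cap i\R=\{0\}$, a sequence $t_n\to\infty$, and constants $C,c>0$, such that for all large $n$,
\[
N_f(t_n)+\omega_f(1/t_n)\le\frac C{t_n},\qquad\|T(t_n)f(A)\|\ge\frac{c\,(\log^*t_n)^\theta}{t_n}.
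\]
\end{theorem}

The construction uses conditional bases, as in \cite{BC91}, and the tensor-power rotation known from perfect state transfer \cite{CDEL}. Each block carries a vector of one conditional basis to a vector of another. Extra damping on these two vectors hides the conditionality from the resolvent, and the orbit stays near them too briefly to be affected by it.

\begin{proof}
All constants in this proof depend only on $\theta$. Let $\|\cdot\|_\pm$ be the $L^2$-norms for the probability measures on $[-\pi,\pi]$ proportional to $|\xi|^{\pm\theta}\,d\xi$, and let $\chi_j(\xi)=e^{ij\xi}$. By Babenko's theorem \cite{Bab48}, there exists $L\ge1$ such that truncating a trigonometric polynomial to any interval of frequencies increases either norm by a factor of at most $L$. The usual estimates for the Dirichlet kernel give
\begin{equation}\label{dirichlet}
\Big\|\sum_{j=1}^n\chi_j\Big\|_+\le Cn^{(1-\theta)/2},\qquad\Big\|\sum_{j=1}^n\chi_j\Big\|_-\ge cn^{(1+\theta)/2}.
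\end{equation}

\emph{The blocks.} Let $d_1$ be an integer which is sufficiently large in terms of $L$. Given $d_j$, let $s_j$ be the least multiple of $2\pi$ exceeding $e^{d_j}$, and let $d_{j+1}=\lceil s_j^2\rceil$. Let $m_j=d_j^4$ and $Y_j=(\C^2)^{\otimes m_j}$. Let $e_j$ and $e_j'$ be the tensor powers of the two standard basis vectors of $\C^2$, and let $\Pi_j$ be the orthogonal projection onto their span.

The $m_j$-th tensor power of the rotation of $\C^2$ through the angle $\pi\tau/2$ has the form $e^{-i\tau Z_j}$, where $Z_j$ is self-adjoint and $\|Z_j\|\le2m_j$. We have $e^{-iZ_j}e_j=e_j'$ and
\begin{equation}\label{brief}
\int_0^1\|\Pi_je^{-i\tau Z_j}e_j\|\,d\tau\le2\int_0^1\cos^{m_j}(\pi\tau/2)\,d\tau\le\frac C{d_j^2}.
\end{equation}
Define
\[
D_j=I+(L-1)\Pi_j,\qquad A_j=is_j+iZ_j+d_jD_j^2.
\]
Then $\|A_j-is_j\|\le3d_j^4$, $\|A_j\|\le2s_j$, and $\|e^{-\tau A_j}\|\le e^{-\tau d_j}$ for $\tau\ge0$. Since $e^{d_j}e^{-A_j}=\exp(-iZ_j-d_j(L^2-1)\Pi_j)$, Duhamel's formula and \eqref{brief} show that $\|e^{d_j}e^{-A_j}e_j-e_j'\|\le C/d_j$. Moreover $\|e^{-d_j}A_j-i\|\le C/d_j$. Hence
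\begin{equation}\label{transfer}
\|A_je^{-A_j}e_j-ie_j'\|\le C/d_j.
\end{equation}
If $s\in\R$ and $(A_j-is)v=D_jw$, then $d_j\|D_jv\|^2=\Re\langle w,D_jv\rangle$, so $\|v\|\le\|D_jv\|\le\|w\|/d_j$. Thus
\begin{equation}\label{blockres}
\|(A_j-is)^{-1}D_j\|\le1/d_j,\qquad s\in\R.
\end{equation}

\emph{Finite sums of blocks.} Let $X_n=Y_1\oplus\dots\oplus Y_n$. For $y=(y_j)\in X_n$, write $y_j=a_je_j+b_je_j'+v_j$ with $\Pi_jv_j=0$, and define a Hilbert space norm by
\[
\|y\|^2=\Big\|\sum_ja_j\chi_j\Big\|_+^2+\Big\|\sum_jb_j\chi_j\Big\|_-^2+\sum_j\|v_j\|^2.
\]
This agrees with the original norm on each $Y_j$. The coordinate projections $P_j$ satisfy
\begin{equation}\label{proj}
\|P_j\|\le L,\qquad\|P_1+\dots+P_j\|\le L,\qquad\|D_j^{-1}P_j\|\le1.
\end{equation}
Let $B_n=\sum_{j=1}^nA_jP_j$, so that $\|B_n\|\le4Ls_n$. Applying $B_ne^{-B_n}$ to $e_1+\dots+e_n$, and using \eqref{dirichlet}, \eqref{transfer} and the convergence of $\sum_j1/d_j$, we obtain
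\begin{equation}\label{large}
\|B_ne^{-B_n}\|\ge cn^\theta\qquad\text{for all large }n.
\end{equation}

We claim that $\|e^{-\tau B_n}\|\le7L$ for all $\tau>0$ and all $n$. Let $k$ be the number of indices $j\le n$ with $\tau s_j\le1$. Since $\|e^{-\tau A_j}-I\|\le2\tau s_j$,
\[
\Big\|\sum_{j\le k}e^{-\tau A_j}P_j\Big\|\le L+2L\tau\sum_{j\le k}s_j\le5L.
\]
The term with $j=k+1$, if present, has norm at most $L$. For $j\ge k+2$ we have $\tau d_j\ge s_{j-1}$, so these terms contribute at most $L\sum_je^{-s_j}\le L$. This proves the claim.

Next we estimate $\delta_n(s):=\|(B_n-is)^{-1}\|^{-1}$. Let $j\ge1$ be the least index such that $|s|<4s_j$. For $k<j$ we have $\|(A_k-is)^{-1}P_k\|\le2L/|s|$. For every $k$ this norm is at most $1/d_k$, by \eqref{blockres} and \eqref{proj}. Hence
\[
\frac1{\delta_n(s)}\le\frac{2L(j-1)}{|s|}+\frac1{d_j}+\frac1{d_j^2},
\]
where the first term is absent if $j=1$. Write $\ell=\log|s|$. Then $\ell\le d_j+3$, and $\ell\ge d_{j-1}\ge\max\{d_1,j-1\}$ if $j\ge2$. As $d_1$ is large, it follows that $\delta_n(s)\ge1$ for all $s$. It also follows that, for $\ell\ge6$,
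\[
\frac1{\delta_n(s)}\le2L\ell e^{-\ell}+\frac1{\ell-3}+\frac1{(\ell-3)^2}\le\frac1\ell+\frac C{\ell^2},
\]
so that $\delta_n(s)\ge\ell-C$. Therefore $|s|e^{-\delta_n(s)}\le C$ for all $s$ and $n$, and so
\begin{equation}\label{small}
|s|e^{-\tau\delta_n(s)}\le Ce^{1-\tau}\le C/\tau,\qquad s\in\R,\ \tau\ge1.
\end{equation}

\emph{The semigroup.} Let $t_0=1$ and $t_n=4Ls_nt_{n-1}$. Since $d_{j+1}\le\exp(\exp d_j)$, we have $\log^*t_n=O(n)$. Let $A$ be the orthogonal direct sum of the operators $B_n/t_n$, which satisfy $\|B_n/t_n\|\le1/t_{n-1}$. Then $\|A\|\le1$, and $T(t)=e^{-tA}$ has norm at most $7L$. By \eqref{delta},
\[
\delta(s)=\inf_{k\ge1}\frac{\delta_k(t_ks)}{t_k},\qquad\text{and}\qquad\Big|\frac{\delta_k(t_ks)}{t_k}-|s|\Big|\le\frac1{t_{k-1}}.
\]
Thus $\delta$ vanishes only at $0$, and $\sigma(A)\cap i\R=\{0\}$.

Fix $n$, and consider $|s|\exp(-t_n\delta_k(t_ks)/t_k)$. If $k\le n$, this is at most $C/t_n$, by \eqref{small} with $\tau=t_n/t_k$. If $k>n$, it is at most $|s|e^{1-t_n|s|}\le1/t_n$. Since $|f(is)|\le|s|$ and $\omega_f(h)\le h$, the first inequality of the theorem follows. Finally, $A=(I+A)f(A)$ and $\|I+A\|\le2$, so \eqref{large} gives
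\[
2\|T(t_n)f(A)\|\ge\|AT(t_n)\|\ge\frac{\|B_ne^{-B_n}\|}{t_n}\ge\frac{cn^\theta}{t_n}
\]
for all large $n$. This proves the second inequality.
\end{proof}

The bound of the semigroup in Theorem~\ref{example} depends on $\theta$. We have not determined the best power of $\log^*t$ for a fixed value of $K$.

\end{document}
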